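# Long time dynamics of 1D Schrödinger map flows with small data in the critical Sobolev space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger maps from $\mathbb R$ into a compact Kähler manifold of negative holomorphic sectional curvature. The data are small only in the scale invariant norm $\dot H^{1/2}$, and no weighted norm is used. (i) The critical norm stays small for all time, and the solution obeys global $L^6$ and bilinear $L^2$ estimates. (ii) For data small in $\dot B^{1/2}_{2,1}$, the curvature need only be negative at the base point. (iii) In both cases the map converges uniformly to a constant, and all its energy is radiated along the rays of the free Schrödinger equation. The target may have any dimension and need not have any symmetry. The main tool is an approximate Lax pair that exists on every Kähler manifold.

## 1. Introduction

Let $\mathcal N$ be a compact connected Kähler manifold with complex structure $J$. The one dimensional Schrödinger map flow is
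$$u_t=J\nabla_xu_x,\qquad u(0)=u_0,\qquad u:\mathbb R\times\mathbb R\to\mathcal N. \tag{1.1}$$
Embed $\mathcal N$ isometrically in $\mathbb R^N$, fix $Q\in\mathcal N$, and let $H_Q^\infty$ be the set of maps with $u-Q\in\bigcap_kH^k$. Norms of $u$ mean norms of $u-Q$. The flow conserves $E=\frac12\int|u_x|^2dx$. It is invariant under the scaling
$$u^{(\kappa)}(t,x)=u(t/\kappa^2,x/\kappa), \tag{1.2}$$
which preserves the $\dot H^{1/2}$ norm.

The local theory goes back to Sulem–Sulem–Bardos [21] and Ding–Wang [6]. On $\mathbb R^d$ with $d\ge2$, small data in the critical space $\dot H^{d/2}$ give global dispersive solutions. This was proved by Bejenaru–Ionescu–Kenig–Tataru [1] for the sphere and by Li [16, 17] for compact Kähler targets.

For $d=1$ global existence is known, by Chang–Shatah–Uhlenbeck [3] and Rodnianski–Rubinstein–Staffilani [20]. The long time behavior is harder to determine, because the cubic nonlinearity is not perturbative. Li [15] proved sharp decay and modified scattering (or scattering) for maps into a surface. He assumed that the data are small in a weighted space of high regularity and that $Q$ is an *intrinsic vanishing point*, which means that $Q$ is a critical point of the Gauss curvature. He also showed that at other points the quartic terms of the equation obstruct the weighted estimates.

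For data that are not localized, Ifrim and Tataru [9] conjectured that small solutions of one dimensional defocusing cubic flows are global and dispersive. They proved this for large classes of scalar equations with phase rotation symmetry [9, 10, 11], and with Martinez [8] they reached data in negative Sobolev spaces. To our knowledge, no such result is known for a non-integrable cubic flow when smallness is assumed only in the critical Sobolev norm. Equation (1.1) is moreover a system with derivative nonlinearity, and in general it has no phase rotation symmetry and no conserved mass.

We prove the one dimensional counterpart of the global estimates of [1, 16, 17] for defocusing targets. Put
$$y_\kappa=(\kappa+\partial_x)^{-1}u_x,$$
which is the part of $u$ at frequencies $\gtrsim\kappa$.

**Theorem 1.1.** *Suppose that $\mathcal N$ has negative holomorphic sectional curvature. There is $\epsilon_*>0$ such that, if $u_0\in H_Q^\infty$ and $\|u_0\|_{\dot H^{1/2}}\le\epsilon_*$, then the solution of (1.1) satisfies*
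$$\sup_{t\in\mathbb R}\|u(t)\|_{\dot H^s}\lesssim_s\|u_0\|_{\dot H^s},\qquad \tfrac14\le s\le\tfrac54, \tag{1.3}$$
$$\sum_{\kappa\in2^{\mathbb Z}}\Big(\kappa^3\|y_\kappa\|^6_{L^6(\mathbb R^2)}+\kappa\big\|\partial_x|y_\kappa|^2\big\|^2_{L^2(\mathbb R^2)}\Big)\lesssim\|u_0\|^4_{\dot H^{1/2}}. \tag{1.4}$$
*In particular $u\in L^6(\mathbb R;\dot B^{1/2}_{6,6})$.*

**Theorem 1.2.** *Suppose only that the holomorphic sectional curvatures at $Q$ are negative. If $u_0\in H^\infty_Q$ is sufficiently small in $\dot B^{1/2}_{2,1}$, then (1.3) and (1.4) hold, and $\sup_t\|u(t)\|_{\dot B^{1/2}_{2,1}}\lesssim\|u_0\|_{\dot B^{1/2}_{2,1}}$.*

Let $z$ be a holomorphic chart with values in $T_Q\mathcal N$, with $z(Q)=0$ and $dz_Q=\mathrm{id}$. We write $z(t,x)$ for the coordinate of $u(t,x)$.

**Theorem 1.3.** *The solutions in Theorems 1.1 and 1.2 satisfy*
$$\|u(t)-Q\|_{L^\infty}+\|u_x(t)\|_{L^3}\to0\qquad(t\to\infty). \tag{1.5}$$
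*There is a positive measure $\mu$ on $\mathbb R$, with $\mu(\mathbb R)=2E$ and $\mu(\{0\})=0$, such that for every bounded continuous $\varphi$*
$$\lim_{t\to\infty}\int\varphi\Big(\frac x{2t}\Big)|u_x|^2dx=\lim_{t\to\infty}\int\varphi(\xi)|\widehat{z_x}(t,\xi)|^2d\xi=\int\varphi\,d\mu, \tag{1.6}$$
$$\lim_{t\to\infty}\big\|\big(\varphi(x/2t)-\varphi(-i\partial_x)\big)z_x(t)\big\|_{L^2}=0. \tag{1.7}$$

**Remark 1.1.** Theorem 1.1 covers every closed oriented surface of negative curvature. The data may have arbitrarily large energy and need not lie in a coordinate chart. No condition is placed on the derivative of the curvature. This is consistent with the rigidity theorem of [15], which concerns weighted bounds.

**Remark 1.2.** The curvature hypothesis cannot be dropped. The sphere carries solitary waves [23] with $1-u\cdot Q=\frac{2a^2}{1+a^2}\operatorname{sech}^2a(x-2t)$. Their $H^1$ norm tends to zero with $a$, and they violate (1.4) and (1.5).

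**Remark 1.3.** Unlike [15], we give no formula for the asymptotic phase. Without weights, the usual logarithmic formula fails even for the defocusing cubic NLS, as shown by Chen [4]. We also do not prove that $\mu$ is absolutely continuous, or that the flow is continuous in $\dot H^{1/2}$.

### 1.1 Main ideas of Theorems 1.1 and 1.2

We use no gauge. At each scale $\kappa$ we smooth $u$ by a *pursuit curve*, which solves
$$\partial_xv_\kappa=\kappa X(u,v_\kappa),\qquad X(u,v)\approx\exp_v^{-1}u.$$
The cubic term of $X$ is copied from the Riccati form of the Lax pair of the Heisenberg chain [22]. On any Kähler manifold the zero curvature equation then holds up to quartic terms. This yields a mass law and a momentum law at each scale, with quintic sources. For integrable equations, exact laws of this kind were used to control Sobolev norms in [2, 7, 13, 14].

A monomial of odd degree cannot be invariant under phase rotation. We show that, as a result, the quintic sources are divergences plus products of two functions in $L^2_{t,x}$. This is how we handle the terms excluded in [15].

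The $L^2_{t,x}$ bounds come from an interaction Morawetz identity [5, 19], whose sextic term is a negative multiple of the holomorphic sectional curvature. The scheme of combining corrected densities with translated interaction functionals is due to Ifrim and Tataru [9]. Bilinear identities for Schrödinger maps also appear in Wang–Zhou [24].

Since $\dot H^{1/2}\not\subset L^\infty$, the map $u$ need not be uniformly close to $v_\kappa$. However, $v_\kappa$ is always close to $v_{2\kappa}$. Large deviations can therefore be charged to higher scales, which carry small weights.

### 1.2 Main idea of Theorem 1.3

At large times, the mass and momentum at scale $\kappa$ determine the Stieltjes transform of the frequency distribution of the energy at $i\kappa$. As $\kappa$ varies, the two laws become the free transport equation in phase space.

*Organization.* Sections 2 and 3 introduce the pursuit curves and their evolution. Section 4 treats quintic terms. Sections 5 and 6 contain the two laws, and Section 7 the Morawetz estimates. Sections 8 and 9 prove the theorems.

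**Notations.** Sums over $\kappa,\lambda$ run over $2^{\mathbb Z}$, and $P_\kappa$ is a Littlewood–Paley projection. The metric is $\langle\cdot,\cdot\rangle$, the Kähler form is $\omega=\langle J\cdot,\cdot\rangle$, and a dot denotes the real Euclidean product. Put $f^h(x)=f(x+h)$ and
$$Kf=(1+\partial_x)^{-1}f=\int_0^\infty e^{-h}f^{-h}dh,\qquad \mathcal Af=\int f^h\,d\nu(h),\quad d\nu=\tfrac14e^{-|h|/2}dh.$$
For a nonnegative sequence $c$, put
$$c^*_\kappa=\sum_{\lambda\ge\kappa}(\kappa/\lambda)^{4/5}c_\lambda+\sum_{\lambda<\kappa}(\lambda/\kappa)^{8/5}c_\lambda.$$

## 2. Setting of the bootstrap and pursuit curves

### 2.1 Preliminaries

By [20], every $u_0\in H^\infty_Q$ generates a unique global solution with $u-Q\in C(\mathbb R;H^k)$ for all $k$.

In Sections 2–7 we fix a compact interval $I\ni0$ and assume that
$$\sup_{t\in I}\|u(t)\|_{\dot H^{1/2}}\le\varepsilon,\qquad \mathrm{Hol}\le-c_*<0\ \text{ on }u(I\times\mathbb R). \tag{2.1}$$
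Here $\mathrm{Hol}$ is the holomorphic sectional curvature and $\varepsilon$ is small. Constants depend only on the embedded manifold and on $c_*$. The symbols $\iint$ and $\|\cdot\|_p$ refer to $I\times\mathbb R$.

Define
$$M_\kappa(t)=\kappa\|y_\kappa(t)\|^2_{L^2_x}=\int\frac{\kappa\xi^2}{\kappa^2+\xi^2}|\hat u|^2d\xi,\qquad \bar M_\kappa=\sup_IM_\kappa,\qquad \varepsilon_\kappa^2=\sup_I\sum_{\lambda\ge\kappa}M_\lambda.$$
Then $\varepsilon_\kappa\lesssim\varepsilon$, $M_\kappa\le2E/\kappa$, $M_\kappa\sim M_{2\kappa}$, and
$$\sum_\kappa\kappa^{2s-1}M_\kappa\sim_s\|u\|_{\dot H^s}^2\quad(0<s<1),\qquad \sum_\kappa M_\kappa^{1/2}\sim\|u\|_{\dot B^{1/2}_{2,1}}. \tag{2.2}$$

In Kähler normal coordinates around any point, the metric and the Christoffel symbols are
$$\langle a,c\rangle_z=(a+T(a,z,z))\cdot c+O(|z|^3),\qquad\Gamma_z(a,c)=T(a,z,c)+O(|z|^2). \tag{2.3}$$
Here $T$ is a fixed multiple of the complex curvature tensor. The vector $T(a,b,c)$ is complex linear and symmetric in $a,c$, and antilinear in $b$. Its Hermitian product with $e$ is symmetric in $b,e$, and is conjugated when $(a,c)$ and $(b,e)$ are exchanged. Moreover
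$$G(a):=\langle T(a,a,a),a\rangle=-\tfrac12\mathrm{Hol}(a)|a|^4.$$

For nearby points $u,v$ put $\zeta=\exp_v^{-1}u$. In the coordinates, write $\delta=u-v$, and let $O_k$ denote a smooth function vanishing to order $k$ at $u=v=0$. The geodesic equation gives
$$\zeta=\delta+\tfrac12T(\delta,v,\delta)+\tfrac16T(\delta,\delta,\delta)+O_4. \tag{2.4}$$
Near the diagonal define
$$X(u,v)=\zeta+\tfrac13T(\zeta,\zeta,\zeta)=\delta+\tfrac12T(\delta,u,\delta)+O_4. \tag{2.5}$$
The first expression is intrinsic. With a cutoff we extend it to a smooth map on $\mathcal N\times\mathcal N$, with $X(u,v)\in T_v\mathcal N$.

### 2.2 Pursuit curves

For each $t$, let $v_\kappa$ solve
$$\partial_xv_\kappa=\kappa X(u,v_\kappa),\qquad v_\kappa(t,-\infty)=Q, \tag{2.6}$$
and put $\rho_\kappa=|u-v_\kappa|$. The scaling (1.2) turns scale $\kappa$ into scale $1$. We therefore work at scale $1$ and write $v=v_1$, $\rho=\rho_1$, $y=y_1=u-Ku$.

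In a chart at $Q$, equation (2.6) reads $v=K(u+O(|u-v|^2))$. This is a contraction on a small ball of $H^1(-\infty,x_0)$ when $x_0$ is sufficiently negative. So $v$ exists there and depends smoothly on $t$. It extends to all $x$ because $\mathcal N$ is compact.

Put
$$\eta=v_x,\qquad b=\nabla_x\eta,\qquad r=\rho+|u_x|,\qquad \ell_\lambda=|v_\lambda-v_{2\lambda}|,\qquad\ell=\sum_{\lambda\ge1}\ell_\lambda.$$
In $\mathbb R^N$ we have
$$\eta=u-v+O(\rho^2),\qquad u_x=\eta+\eta_x+O(\rho r),\qquad \eta_x=b+O(\rho^2). \tag{2.7}$$
Thus $|\eta|\sim\rho$ and $|\eta|+|b|\sim r$ where $\rho$ is small. By compactness, expansions such as (2.7) hold trivially where $\rho\gtrsim1$. We will only verify them for small $\rho$.

**Lemma 2.1.** *At each $t\in I$:*

(a) *$|v-Ku|\lesssim K(\rho^2)$, $\ \|\rho\|^2_{L^2_x}\sim M_1$, and $\|\rho\|_{L^\infty_x}\lesssim\|y\|_{L^\infty_x}$.*

(b) *$\|\ell_\lambda\|^2_{L^\infty_x}+\lambda\|\ell_\lambda\|^2_{L^2_x}\lesssim M_\lambda$, and $\rho_\lambda\le\ell$ for $\lambda\ge1$.*

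(c) *For $k=2,4$, we have $\mathcal A(\rho^{k+1})\lesssim\varepsilon\mathcal A(\rho^k)$ and $\int\rho^{k+1}dx\lesssim\varepsilon\int\rho^kdx$.*

*Proof.* Let $w=v-Ku$. Then $(1+\partial_x)w=O(\rho^2)$ and $u-v=y-w$, so
$$|w|\lesssim K(\rho^2)\lesssim K(|y|^2+|w|^2).$$
Since $w(-\infty)=0$, continuity in $x$ gives $\|w\|_{L^\infty}\lesssim\|K|y|^2\|_{L^\infty}\le M_1$. The same inequality on left half-lines then gives $\|w\|_{L^2}\lesssim M_1$. This proves (a).

By (a), its proof, and scaling,
$$v_1-v_2=-(2+\partial_x)^{-1}y+O_{L^2\cap L^\infty}(M_1).$$
Also $v_\lambda\to u$ uniformly as $\lambda\to\infty$. This proves (b).

For (c), note that $\|y\|_{H^{1/2}}\lesssim\varepsilon$. On any unit interval, the mean and the BMO norm of $\rho$ are therefore at most $C\varepsilon$. Apply the Calderón–Zygmund decomposition at height $C\varepsilon$. Outside the selected intervals, $\rho\le C\varepsilon$. On a selected interval $I'$ the mean of $\rho$ is comparable to $\varepsilon$, so the John–Nirenberg inequality [12] gives
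$$\int_{I'}\rho^{k+1}\lesssim\varepsilon^{k+1}|I'|\lesssim\varepsilon\int_{I'}\rho^k.$$
Now sum over unit intervals. ∎

### 2.3 The space-time norm

Let
$$\psi=\tfrac1{\sqrt2}(\eta-iJ\eta),\qquad\psi'=\tfrac1{\sqrt2}(b-iJb),\qquad n=\langle\eta,b\rangle,\qquad j=\langle J\eta,b\rangle.$$
Here $\psi,\psi'\in\mathbb C^N$ and $\psi_x=\psi'+O(\rho^2)$. Define
$$B_h=\big|\psi'\otimes\overline{\psi^h}+\psi\otimes\overline{\psi'^h}\big|.$$
Expanding the squares gives
$$B_h^2=|b|^2|\eta^h|^2+|\eta|^2|b^h|^2+2nn^h-2jj^h,\qquad|\psi'\otimes\psi^h-\psi\otimes\psi'^h|^2=B_h^2-4nn^h. \tag{2.8}$$
If we write $b=kJ\eta+b^\perp$ with $k\in\mathbb R$ and $b^\perp\perp J\eta$, then
$$|n|\le|\eta||b^\perp|\le B_0. \tag{2.9}$$

The quantity to be controlled is
$$D=\iint\Big(\rho^4r^2+B_0^2+\int B_h^2\,d\nu(h)\Big).$$
It dominates $\|\rho\|_6^6$. Let $D_\kappa$ be the same quantity for $u^{(\kappa)}$ on the time interval $\kappa^2I$. Thus $D=D_1$, and we write $D^*=D_1^*$.

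By Lemma 2.1(a), $D_\kappa\lesssim\kappa|I|E\|\rho_\kappa\|_\infty^2$. Hence $(D_\kappa)$ is a bounded sequence, with a bound that depends for now on $u$ and $I$.

**Lemma 2.2.** *For $0\le k\le2$,*
$$\iint\ell^{4+k}r^2\lesssim\varepsilon^k\sum_{\lambda\ge1}\lambda^{-4/5}D_\lambda\le\varepsilon^kD^*. \tag{2.10}$$
*Moreover,*
$$\iint\big(\rho^2\mathcal A(\rho^2)+\mathcal A(\rho^4)\big)r^2\lesssim\iint\rho^4r^2+\varepsilon^2D\lesssim D. \tag{2.11}$$

*Proof.* Hölder's inequality gives $\ell^q\lesssim_q\sum_{\lambda\ge1}\lambda^{1/5}\ell_\lambda^q$. We have $\ell_\lambda\lesssim\min(\varepsilon,\rho_\lambda+\rho_{2\lambda})$ and $r\le\ell+|u_x|$. Scaling gives
$$\iint\rho_\lambda^4\big(|u_x|^2+\lambda^2\rho_\lambda^2\big)\le\lambda^{-1}D_\lambda.$$
These facts imply (2.10).

By Lemma 2.1(c), $\mathcal A(\rho^k)\le2\mathcal A(\rho^k1_{\rho\le C\varepsilon})$ for $k=2,4$. So for (2.11) it suffices to estimate $(\rho+\rho^h)\rho^hr$ when $\rho^h\le C\varepsilon$.

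If $\rho\ge\rho^h$, this expression is at most $2\rho^2r$. If $\rho<\rho^h$, both distances are small. Then $|b||\eta^h|\le B_h+|\eta||b^h|$ bounds it by $C(\varepsilon B_h+(\rho^2r)^h)$. Square and integrate. ∎

## 3. An approximate Lax pair

A *form of degree $k$* is a homogeneous polynomial $P(v;\eta,\eta_x)$ of degree $k$, at most quadratic in $\eta_x$, whose coefficients are smooth functions of $v$. We write $P=P^0+P^1+P^2$ according to the degree in $\eta_x$.

We will use the following consequence of Taylor's formula and (2.7). Suppose that an expression is smooth in $(u,v)$, is polynomial of degree $l\le2$ in $u_x$, and is $O(\rho^{k-l}r^l)$ for all values of these variables. Then it equals a form of degree $k$, of degree at most $l$ in $\eta_x$, plus $O(\rho^{k+1-l}r^l)$.

Define $Y,Z\in T_v\mathcal N$ by
$$Y=\partial_uX(Ju_x)-JX,\qquad v_t=Y+Z.$$

**Lemma 3.1.** *We have*
$$Y=J\big(b-T(\eta,b,\eta)\big)+O(\rho^3r), \tag{3.1}$$
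*with a remainder that is affine in $u_x$. There is an $\mathbb R^N$-valued quartic form $R$ such that*
$$Z_x+Z=R+O(\rho^3r^2+\rho|Z|). \tag{3.2}$$
*Furthermore,*
$$\iint\rho^2(|Z|+\mathcal A|Z|)\lesssim D,\qquad\iint\rho^3(|Z|+\mathcal A|Z|)\lesssim\varepsilon D. \tag{3.3}$$

*Proof.* Fix $(t,x)$ and use normal coordinates centered at $u(t,x)$, so that $v=-\delta$ at this point. By (2.5),
$$X=\delta+O(\rho^4),\qquad\partial_vX=-\mathrm{id}+O(\rho^3),\qquad\partial_uX\,a=a+\tfrac12T(\delta,a,\delta)+O(\rho^3|a|).$$
With errors $O(\rho^2|a||c|)$, we also have
$$\partial_u^2X(a,c)=T(a,c,\delta)+T(c,a,\delta),\qquad\partial_v\partial_uX(c,a)=-T(c,a,\delta).$$

Put $a=u_x$, $\beta=a-\delta$ and $\tau=T(\delta,\delta,\delta)$. Since $b=\partial_uX\,a+\partial_vX\,\eta+\Gamma_v(\eta,\eta)$, we obtain
$$b=\beta+\tfrac12T(\delta,\beta,\delta)-\tfrac12\tau+O(\rho^3r),\qquad Y=i\big(\beta-\tfrac12T(\delta,a,\delta)\big)+O(\rho^3r). \tag{3.4}$$
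This gives (3.1).

The identity $\partial_tv_x=\partial_xv_t$ reads $\nabla_xZ-(\nabla_vX)Z=\mathcal R$, where in coordinates
$$\mathcal R=\partial_uX\,u_t+\partial_vX\,Y-\partial_xY.$$
By (1.1) the terms containing $u_{xx}$ cancel exactly. So $\mathcal R$ is smooth in $(u,v)$ and quadratic in $u_x$. At our point,
$$\mathcal R=\partial_vX\,Y-\partial_u^2X(a,ia)-\partial_v\partial_uX(X,ia)+i\,\partial_uX\,a+i\,\partial_vX\,X.$$
Put $S=T(\delta,a,\delta)$. Up to $O(\rho^2r^2)$, these five terms are
$$-i(a-\delta-\tfrac12S),\qquad0,\qquad-iS,\qquad i(a+\tfrac12S),\qquad-i\delta.$$
Their sum is zero, so $\mathcal R=O(\rho^2r^2)$. Since $\nabla_vX=-\mathrm{id}+O(\rho)$ and $Z_x=\nabla_xZ+O(\rho|Z|)$, we get (3.2).

Finally, $Z(-\infty)=0$ and $\int_{x-h}^x\rho\lesssim\varepsilon h^{1/2}$. Gronwall's inequality gives
$$|Z|\lesssim\int_0^\infty e^{-3h/4}(\rho^2r^2)^{-h}dh,\qquad\text{and hence}\qquad|Z|+\mathcal A|Z|\lesssim\mathcal A(\rho^2r^2). \tag{3.5}$$
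Now (3.3) follows from (2.11) and Lemma 2.1(c). ∎

## 4. Estimates of quintic terms

Write $S\simeq S'$ if $S-S'=\partial_xf+g$ with
$$|f|\lesssim\rho^4r+\rho K(\rho^3r),\qquad\|g\|_1\lesssim D. \tag{4.1}$$
By (2.10), $\|\rho^3r\|_2\lesssim\varepsilon(D^*)^{1/2}$. Hence such an $f$ satisfies $\|f\|_{3/2}\lesssim\varepsilon(D^*)^{2/3}$.

**Lemma 4.1.** *Let $\phi$ be a component of $\psi$ or of $\bar\psi$.*

(i) *If $P$ is a quintic form, then $P^1\simeq0$. If in addition $P^2(v;a,Ja)=0$ for all $v\in\mathcal N$ and $a\in T_v\mathcal N$, then $P^2\simeq0$.*

(ii) *If $P$ is a quartic form, then $\phi KP\simeq\phi P^0$. Moreover $\phi Z\simeq\phi R^0$.*

(iii) *If $P$ is a quintic form, then $P^0=\partial_xf+g$ with $\|f\|_{3/2}\lesssim\varepsilon(D^*)^{2/3}$ and $\|g\|_1\lesssim D^*$.*

*Proof.* The vectors $\eta$ and $J\eta$ are constant linear combinations of $\psi$ and $\bar\psi$. For $k=1,\dots,5$, let $\phi_k$ be a component of $\psi^{h_k}$ (and put $\sigma_k=1$) or of $\overline{\psi^{h_k}}$ (and put $\sigma_k=-1$). By (2.8) and (2.9),
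$$\|\sigma_1(\partial_x\phi_1)\phi_k-\sigma_k\phi_1\partial_x\phi_k\|_2\lesssim\|B_{h_k-h_1}\|_2+D^{1/2}. \tag{4.2}$$
A product of three translates of $\rho$ has $L^2$ norm at most $D^{1/2}$. The sum $\sum\sigma_k$ is odd, hence nonzero. If $A$ is a smooth function of a translate of $v$, then $A_x$ is bounded by a translate of $C\rho$. The Leibniz rule therefore gives
$$A(\partial_x\phi_1)\phi_2\cdots\phi_5=\frac{\sigma_1}{\sum\sigma_k}\partial_x(A\phi_1\cdots\phi_5)+g,\qquad\|g\|_1\lesssim D+\sum_k\|B_{h_k-h_1}\|_2^2. \tag{4.3}$$

(i) The first claim is (4.3) with all $h_k=0$. For the second, replace $\eta_x$ by $b=kJ\eta+b^\perp$. By (2.9) and the hypothesis, $|P^2|\lesssim B_0\rho^2r+\rho^4r^2$.

(ii) Averaging (4.3) against $e^{-h}dh$ gives $\phi KP^1\simeq0$.

Next, $KP^0=P^0-K\partial_xP^0$, and $\partial_xP^0$ is a quartic form linear in $\eta_x$, plus $O(\rho^5)$. Thus $\phi KP^0\simeq\phi P^0$.

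In each monomial of $\phi\,(P^2)^{-h}$, use (4.2) to move one derivative onto $\phi$. The error is the left side of (4.2) times a factor bounded by $(\rho^2r)^{-h}$, so it contributes $O(D)$ in $L^1$. What remains is $\phi_xK\tilde P$, with $\tilde P$ quartic and linear in $\psi_x,\bar\psi_x$. By the cases already treated,
$$\phi_xK\tilde P=\partial_x(\phi K\tilde P)+\phi K\tilde P-\phi\tilde P\simeq0.$$

Finally, (3.2) gives $|\phi(Z-KR)|\lesssim\rho K(\rho^3r^2+\rho|Z|)$. This is $O(D)$ in $L^1$, by (2.11), (3.3) and the inequality $\rho\rho^{-h}\le\rho^2+(\rho^{-h})^2$.

(iii) Put $S_\lambda=P^0(v_\lambda;\partial_xv_\lambda)$. This is $O(\lambda^5)$, so
$$P^0=\sum_{\lambda\le1}(S_\lambda-S_{\lambda/2}).$$
Consider the term $\lambda=1$. Let $\tilde K=(1+2\partial_x)^{-1}$ and $H=\frac12(1+\tilde K)$. We have
$$u=v+v_x+O(\rho^2)=v_{1/2}+2\partial_xv_{1/2}+O(\rho_{1/2}^2).$$
Apply $\partial_x\tilde K=1-H$ to both expressions. This gives
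$$\partial_xv_{1/2}=H\eta+O\big(H(\rho^2+\rho_{1/2}^2)\big).$$
Since $|v-v_{1/2}|\le\rho+\rho_{1/2}$, it follows that
$$\|S_{1/2}-P^0(v;H\eta)\|_1\lesssim\|\rho\|_6^6+\|\rho_{1/2}\|_6^6\lesssim D_1+D_{1/2}.$$

Now $\eta-H\eta=\tilde K\eta_x$. Hence $P^0(v;\eta)-P^0(v;H\eta)$ is a finite sum of averages of the left side of (4.3). In each average, the differences $h_k-h_1$ with $k\ne1$ have distributions bounded by $C\nu$. Therefore $S_1-S_{1/2}=\partial_xf+g$, where by (2.10)
$$\|g\|_1\lesssim D_1^*,\qquad\|f\|_{3/2}\lesssim\|\rho\|_{15/2}^5\lesssim\varepsilon(D_1^*)^{2/3}.$$

By scaling, the corresponding bounds for $S_\lambda-S_{\lambda/2}$ are $\lambda^2D_\lambda^*$ and $\lambda^2\varepsilon(D_\lambda^*)^{2/3}$. They can be summed, because $D_\lambda^*\le\lambda^{-8/5}D^*$ for $\lambda\le1$. ∎

## 5. Almost conservation of mass

From now on $\tau=T(\eta,\eta,\eta)$ and $G=G(\eta)$. This agrees with the earlier use of $\tau$ up to $O(\rho^4)$. Put $m_0=|\eta|^2-\frac12G$.

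**Proposition 5.1.** *There is a smooth function $L$ on $T\mathcal N$, which is a homogeneous quintic polynomial on each fiber, such that $m=m_0+L(v;\eta)$ satisfies*
$$m_t+2j_x=\partial_xf_1+g_1, \tag{5.1}$$
*with $f_1,g_1$ as in (4.1). Consequently*
$$\bar M_\kappa\lesssim M_\kappa(0)+D_\kappa. \tag{5.2}$$

*Proof.* View $m$ as a function on $T\mathcal N$. Its horizontal gradient $m_v$ is a polynomial in $\eta$ of size $O(\rho^4)$. Its vertical gradient is $m_\eta=2\eta-2\tau+L_\eta$. Since $\nabla_t\eta=\nabla_x(Y+Z)$,
$$m_t=\partial_x\langle m_\eta,Y\rangle+\langle m_v-\nabla_xm_\eta,Y\rangle+\langle m_v,Z\rangle+\langle m_\eta,\nabla_xZ\rangle.$$

The symmetries of $T$ give $\langle T(\eta,b,\eta),J\eta\rangle=-\langle J\tau,b\rangle$. With (3.1), this yields
$$\langle m_\eta,Y\rangle=-2j+O(\rho^4r).$$
By (3.2), (3.3) and Lemma 4.1(ii), the two terms containing $Z$ are
$$\simeq2\eta\cdot(R-Z)\simeq2\eta\cdot(R^1+R^2).$$

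For the remaining term we use
$$\nabla_xm_\eta=2b-4T(b,\eta,\eta)-2T(\eta,b,\eta)+L_{\eta\eta}b+O(\rho^4),$$
where the remainder is a polynomial in $\eta$. The quadratic part of $\langle\nabla_xm_\eta,Y\rangle$ is $2\langle b,Jb\rangle=0$. Its quartic part is
$$-2\langle b,JT(\eta,b,\eta)\rangle-2\langle T(\eta,b,\eta),Jb\rangle-4\langle T(b,\eta,\eta),Jb\rangle.$$
This also vanishes, because $J$ is skew and $T(\cdot,\eta,\eta)$ is Hermitian. Every quintic term of $\langle m_v-\nabla_xm_\eta,Y\rangle$ contains a factor $b$.

Altogether, using Lemma 4.1(i) for the terms linear in $b$,
$$m_t+2j_x\simeq P^2(v;\eta,b)-L_{\eta\eta}(b,Jb),$$
where the quintic form $P^2$ does not depend on $L$. At $b=J\eta$, the right side equals
$$P^2(v;\eta,J\eta)+4\langle L_\eta,J\eta\rangle.$$
The operator $L\mapsto\langle L_\eta,J\eta\rangle$ multiplies polynomials of bidegree $(k,5-k)$ by $i(2k-5)$, so it is invertible. Choose $L$ so that the last expression vanishes. Then Lemma 4.1(i) gives (5.1).

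Since $m=\rho^2+O(\rho^3)$, Lemma 2.1 gives $\int m\,dx\sim M_1$. Integrating (5.1) and rescaling proves (5.2). ∎

## 6. Almost conservation of momentum

The momentum will be twice the symplectic area between the curves $u$ and $v$. Let $\omega_u,\omega_v$ be the pullbacks of $\omega$ to $\mathcal N\times\mathcal N$.

**Lemma 6.1.** *There is a smooth 1-form $\theta=\omega(V^+,du)+\omega(V^-,dv)$ on $\mathcal N\times\mathcal N$ such that $d\theta=2(\omega_u-\omega_v)$ near the diagonal and, in normal coordinates,*
$$V^+=\delta-\tfrac12T(\delta,u,\delta)+O_4,\qquad V^-=\delta+\tfrac12T(\delta,v,\delta)+O_4.$$

*Proof.* First take $V^-=\zeta-\frac16T(\zeta,\zeta,\zeta)$ and $V^+(u,v)=-V^-(v,u)$. By (2.4) these have the stated expansions.

Let $\alpha=i(z+\frac12T(z,z,z))\cdot dz$. By (2.3), $d\alpha=2\omega+O(|z|^3)$ and
$$\theta=\alpha(u)-\alpha(v)+d\big[i\big(u+\tfrac14T(u,v,u)\big)\cdot v\big]+O_4.$$
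So $d\theta-2(\omega_u-\omega_v)$ is a closed form that vanishes to third order on the diagonal. The homotopy $(\exp_v(s\zeta),v)$, $0\le s\le1$, gives it a primitive that vanishes to fourth order. Subtract this primitive from $\theta$, and cut off away from the diagonal. ∎

The cutoff destroys the identity for $d\theta$ where $u$ is far from $v$. We repair it with the curves $v_\lambda$, $\lambda\ge1$.

Near the diagonal of $\mathcal N^3$, the 1-form $\theta(u,v)-\theta(u,v')-\theta(v',v)$ is closed, and its pullback to $\{v=v'\}$ is zero. It therefore has a primitive $A(u,v',v)$ that vanishes on $\{v=v'\}$. Extend $A$ by a cutoff. Then
$$|A|\lesssim|v-v'|\big(|u-v|+|u-v'|\big).$$
Moreover, for some $c_0>0$, the smooth 1-form
$$\Xi=dA+\theta(u,v')+\theta(v',v)-\theta(u,v)$$
vanishes near the set $\{|u-v|\le c_0,\ |v-v'|\le c_0\}$.

Let $A_\lambda,\Xi_\lambda$ be the pullbacks by $(u,v_{2\lambda},v_\lambda)$. On $I\times\mathbb R$ we have $\Xi_\lambda=0$ for all large $\lambda$. For any sufficiently large $\Lambda$,
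$$\vartheta:=\theta(u,v)+\sum_{\lambda\ge1}\Xi_\lambda=\theta(u,v_\Lambda)+\sum_{1\le\lambda<\Lambda}\big(\theta(v_{2\lambda},v_\lambda)+dA_\lambda\big). \tag{6.1}$$
In the last expression $\theta$ is evaluated only near the diagonal. Hence, everywhere,
$$d\vartheta=2(u^*\omega-v^*\omega). \tag{6.2}$$

Define
$$p=\vartheta(\partial_x),\qquad\Phi=\int_{-\infty}^xp.$$
In (6.1), the first term on the right contributes $O(E/\Lambda)$ to $\Phi$. By Lemma 2.1, the term with index $\lambda$ contributes $O(M_\lambda+\ell_\lambda\ell)$. Letting $\Lambda\to\infty$ and using $\|\ell\|_{L^2_x}\lesssim\varepsilon_1$, we get
$$|\Phi|\lesssim\varepsilon_1^2+\ell^2,\qquad|\mathcal A\Phi|+|\mathcal Ap|\lesssim\mathcal A|\Phi|\lesssim\varepsilon_1^2. \tag{6.3}$$

To estimate the forms $\Xi_\lambda$, let $Z_\lambda$ be the part of $\partial_tv_\lambda$ that corresponds to $Z$ under scaling. Put
$$\Sigma=\sum_{\lambda\ge1}1_{\rho_\lambda>c_0}(|u_x|+\lambda),\qquad\Sigma'=\sum_{\lambda\ge1}1_{\rho_\lambda>c_0/2}|Z_\lambda|.$$
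By (2.10) at scale $\lambda$ with $k=1$, the $\lambda$-th term of $\Sigma$ has squared $L^2$ norm
$$\lesssim\varepsilon\lambda^{-1}\sum_{\kappa\ge\lambda}(\lambda/\kappa)^{4/5}D_\kappa\le\varepsilon\lambda^{-1/5}D^*.$$
By (3.3), the $\lambda$-th term of $\Sigma'$ has $L^1$ norm $\lesssim\varepsilon\lambda^{-1}D_\lambda$. Thus
$$\iint(\Sigma^2+\Sigma')\lesssim\varepsilon D^*,\qquad\text{and pointwise}\qquad(1+r)\Sigma\lesssim\Sigma^2. \tag{6.4}$$

**Proposition 6.2.** *We have*
$$\Phi_t=\pi_x-\Pi+f_2+\int_{-\infty}^xg_2, \tag{6.5}$$
*where $\|f_2\|_{3/2}\lesssim\varepsilon(D^*)^{2/3}$, $\|g_2\|_1\lesssim D^*$, and*
$$\begin{aligned}
p&=j-\tfrac12\langle J\tau,b\rangle+O(\rho^4r+\Sigma),\qquad\pi=n+O(\rho^3r+\Sigma),\\
\Pi&=2|b|^2+\Pi_4+O(\rho^3r^2+\rho|Z|+\Sigma^2+\Sigma'),\\
\Pi_4&=\tfrac12G-2\langle\tau,b\rangle-2\langle T(b,\eta,\eta),b\rangle-\tfrac52\langle T(\eta,b,\eta),b\rangle.
\end{aligned} \tag{6.6}$$

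*Proof.* By (6.2),
$$p_t-\partial_x\vartheta(\partial_t)=2\omega(u_t,u_x)-2\omega(v_t,v_x).$$
Equation (1.1) gives $2\omega(u_t,u_x)=-\partial_x|u_x|^2$. By (3.1), for some quintic form $P$,
$$-2\omega(v_t,v_x)=\partial_xm_0+P^0+P^1+2\langle J\eta,Z\rangle+O(\rho^5r).$$
By Lemma 4.1, the terms after $\partial_xm_0$ equal $\partial_xf_2+g_2$, with the stated bounds. Hence
$$\Phi_t=\vartheta(\partial_t)-|u_x|^2+m_0+f_2+\int_{-\infty}^xg_2.$$

In $\Xi_\lambda(\partial_t)$, apply the Leibniz rule to the term containing $u_t=J\nabla_xu_x$. For the other terms use $|\partial_tv_\lambda|\lesssim\lambda(|u_x|+\lambda)+|Z_\lambda|$, and note that $\rho_\lambda>c_0$ implies $\rho_{2\lambda}>c_0/2$. This gives
$$\sum\Xi_\lambda(\partial_x)=O(\Sigma),\qquad\sum\Xi_\lambda(\partial_t)=\partial_xO(\Sigma)+O(\Sigma^2+\Sigma').$$
Also
$$\theta(u_t,v_t)=\langle V^+,\nabla_xu_x\rangle+\omega(V^-,Y)+O(\rho|Z|).$$
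Apart from these errors, (6.5) therefore holds with
$$\pi=\langle V^+,u_x\rangle-|\eta|^2,\qquad\Pi=\langle\nabla_xV^+,u_x\rangle-\omega(V^-,Y)+|u_x|^2-m_0-2n.$$

We compute these in the coordinates of (3.4). Omitting terms of order at least five in $(\delta,a)$, we have
$$\begin{aligned}
|\eta|^2&=|\delta|^2+G,&n&=\delta\cdot\beta+\tfrac32\tau\cdot\beta-\tfrac12G,\\
\theta(u_x,v_x)&=i\delta\cdot\beta,&j&=i\delta\cdot\beta+\tfrac12i\tau\cdot\beta,\\
\omega(V^-,Y)&=\delta\cdot\beta-\tfrac12G,&\langle\nabla_xV^+,u_x\rangle&=\big(\beta-\tfrac12T(\delta,a,\delta)\big)\cdot a,\\
\langle V^+,u_x\rangle&=\delta\cdot a,&|b|^2&=|\beta|^2+\big(T(\beta,\delta,\delta)+T(\delta,\beta,\delta)-\tau\big)\cdot\beta.
\end{aligned}$$
To the same order, it follows that
$$\Pi=2|\beta|^2+\tfrac12G-4\tau\cdot\beta-\tfrac12T(\delta,\beta,\delta)\cdot\beta.$$
These formulas give (6.6). ∎

## 7. Interaction Morawetz estimates

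**Proposition 7.1.** *Under (2.1),*
$$D_\kappa\lesssim\varepsilon_\kappa^2\bar M_\kappa^*+\varepsilon^{1/4}D_\kappa^*. \tag{7.1}$$

*Proof.* By scaling we may take $\kappa=1$.

**Step 1. The sources.** We have $|p|+|\pi|\lesssim\rho r+\Sigma$. By (2.11) and (6.4),
$$\|\rho(|p|+\mathcal A|p|)\|_2\lesssim(D^*)^{1/2}.$$
Also $\|m\|_3\lesssim D^{1/3}$ and $\|m\|_{L^\infty_tL^1_x}\lesssim\varepsilon^2$. The bounds on $f_1,f_2,g_2$ then give
$$\iint|f_1|(|p|+\mathcal A|p|)+\iint(|m|+\mathcal A|m|)\Big(|f_2|+\int_{-\infty}^x|g_2|\Big)\lesssim\varepsilon D^*. \tag{7.2}$$

**Step 2. Positivity.** Put
$$\mathcal D=m_x\pi+m\Pi-2jp.$$
Since $m_x=2n+O(\rho^3r)$, the quartic part of $\mathcal D$ is
$$2n^2+2|\eta|^2|b|^2-2j^2=B_0^2.$$
Up to $O(B_0\rho^3r)$, its sextic part is
$$|\eta|^2\Pi_4-G|b|^2+j\langle J\tau,b\rangle.$$
By (2.9), replacing $b$ by $kJ\eta$ in this expression costs $O(B_0\rho^3r)$. For $b=kJ\eta$, the last two terms cancel and $\Pi_4=\frac12(1+k^2)G$. Hence
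$$\mathcal D=B_0^2+\tfrac12G\big(|\eta|^2+|b|^2\big)+O\big(B_0\rho^3r+\rho^5r^2+\rho^3|Z|+\Sigma^2+\Sigma'\big). \tag{7.3}$$
By (2.10), (3.3) and (6.4), the error has $L^1$ norm $O(\varepsilon D^*)$.

The curvature hypothesis in (2.1) gives
$$G\big(|\eta|^2+|b|^2\big)\ge c\rho^4r^2-C\rho^5r^2. \tag{7.4}$$
This is the only place where that hypothesis is used.

**Step 3. The diagonal estimate.** Choose a smooth function $W$ such that $W(s)=s$ for $|s|\le\varepsilon^{1/4}$, and
$$|W(s)|\le\min(|s|,2\varepsilon^{1/4}),\qquad|W'|\le1,\qquad|W''|\lesssim\varepsilon^{-1/4}.$$
By (5.1) and (6.5), with $W$ evaluated at $\Phi$,
$$\frac d{dt}\int mW=-\int W'\mathcal D-\int W''pm\pi+\int(g_1W-f_1W'p)+\int mW'\Big(f_2+\int_{-\infty}^xg_2\Big).$$
After integration in time, the last two integrals contribute $O(\varepsilon^{1/4}D^*)$, by (4.1) and (7.2).

Where $W'\ne1$ or $W''\ne0$, the bound (6.3) forces $\ell\gtrsim\varepsilon^{1/8}$. Thus
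$$|(W'-1)\mathcal D|+|W''pm\pi|\lesssim\varepsilon^{-3/8}\big(\ell^5r^2+\rho^3|Z|+\Sigma^2+\Sigma'\big).$$
The integral of the right side is $O(\varepsilon^{5/8}D^*)$.

For the boundary terms, (6.3) and Lemma 2.1(b) give
$$\Big|\int mW\,dx\Big|\lesssim\varepsilon_1^2M_1+\int\ell^4dx\lesssim\varepsilon_1^2M_1+\sum_{\lambda\ge1}\lambda^{-4/5}M_\lambda^2\lesssim\varepsilon_1^2\bar M_1^*.$$
Together with (7.3) and (7.4), these estimates prove
$$\iint(B_0^2+\rho^4r^2)\lesssim\varepsilon_1^2\bar M_1^*+\varepsilon^{1/4}D^*. \tag{7.5}$$

**Step 4. The translated estimate.** Now differentiate $\int m\,\mathcal A\Phi\,dx$. By (6.3) and (7.2),
$$\Big|\iint\big(m_x\mathcal A\pi+m\mathcal A\Pi-2j\mathcal Ap\big)\Big|\lesssim\varepsilon_1^2\bar M_1+\varepsilon D^*.$$
By (2.8) and the symmetry of $\mathcal A$, the quartic part of this integral is $\iint\int B_h^2\,d\nu(h)$. The rest is bounded by a constant times the integral of
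$$\big[\rho^3r\mathcal A(\rho r)+\mathcal A(\rho^4)r^2+\mathcal A(\rho^2)\rho^2r^2\big]+\big[\mathcal A(\rho^2)\rho|Z|+\Sigma(|\mathcal Am_x|+|\mathcal Aj|)+\Sigma^2+\Sigma'\big].$$

By Cauchy–Schwarz and (2.11), the first bracket contributes $O(\iint\rho^4r^2+\varepsilon^2D)$.

For the second bracket we use
$$\rho\mathcal A(\rho^2)\le\rho^3+\mathcal A(\rho^3),\qquad|\mathcal Am_x|\lesssim1,\qquad|\mathcal Aj|\lesssim1+\mathcal A(\rho^3r+\Sigma).$$
The last bound comes from (6.3) and (6.6). By (2.10), (3.3) and (6.4), the second bracket contributes $O(\varepsilon D^*)$.

Combining these bounds with (7.5) proves (7.1). ∎

## 8. Proof of Theorems 1.1 and 1.2

**Closing the bootstrap.** Assume (2.1) and put $c_\kappa=M_\kappa(0)$. By (5.2) and (7.1),
$$D_\kappa\le C\varepsilon_\kappa^2c_\kappa^*+C\varepsilon^{1/4}D_\kappa^*. \tag{8.1}$$
The positive operator $c\mapsto c^*$ is bounded on $\ell^1$ and on $\ell^\infty$ with weight $\kappa^\gamma$, uniformly for $-\frac12\le\gamma\le\frac32$. It is also bounded on $\ell^{1/2}$.

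Since $(D_\kappa)$ is bounded, we may iterate (8.1), and the remainder tends to zero for small $\varepsilon$. We obtain
$$\sum\kappa^\gamma D_\kappa\lesssim\sum\kappa^\gamma\varepsilon_\kappa^2c_\kappa^*\lesssim\varepsilon^2\sum\kappa^\gamma c_\kappa,\qquad\sum D_\kappa^{1/2}\lesssim\varepsilon\sum c_\kappa^{1/2}. \tag{8.2}$$
With (5.2) and (2.2), this proves (1.3) on $I$ for $\frac14\le s<1$. It also proves the Besov bound on $I$. The constants do not depend on $I$ or $\varepsilon$.

In particular, $\sup_I\|u\|_{\dot H^{1/2}}\le C_0\|u_0\|_{\dot H^{1/2}}$. For Theorem 1.1, take $\varepsilon=2C_0\|u_0\|_{\dot H^{1/2}}$. By continuity in time, (2.1) then holds on every $I$.

For Theorem 1.2, run the same continuity argument with the $\dot B^{1/2}_{2,1}$ norm. This norm controls both $\|u\|_{\dot H^{1/2}}$ and $\|u-Q\|_{L^\infty}$, so its smallness implies both parts of (2.1).

In either case, (2.1) holds on every $I$ with $\varepsilon\sim\|u_0\|_{\dot H^{1/2}}$. Therefore, on the whole time axis,
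$$\sum_\kappa D_\kappa\lesssim\|u_0\|^4_{\dot H^{1/2}}. \tag{8.3}$$

**The space-time bound.** By Lemma 2.1(a), (2.7) and the identity $y=Ku_x$,
$$|y-\eta|\lesssim\rho^2+K(\rho^2),\qquad|y_x-\eta_x|\lesssim\rho r+K(\rho r). \tag{8.4}$$
Hence $\|y\|_6^6\lesssim D$. Also
$$|y\cdot y_x-n|\lesssim\big(\rho^2+K(\rho^2)\big)(r+Kr)+\rho K(\rho r).$$
By (2.9) and (2.11), $\|\partial_x|y|^2\|_2^2\lesssim D$. Rescaling and using (8.3) proves (1.4).

**The range $1\le s\le\frac54$.** The case $s=1$ is conservation of energy, so let $s>1$. By (3.4), $|u_x|^2=|\eta+b|^2+O(\rho^2r^2)$. Since $2n=\partial_x|\eta|^2$, this gives
$$2E-\int m\,dx=\|b\|^2_{L^2_x}+O\big(\|\rho r\|^2_{L^2_x}\big).$$
Lemma 2.1(a) gives $\|\rho r\|^2_{L^2_x}\lesssim E\min(1,E)$. By (5.1) and (8.4),
$$\|y_x(t)\|^2_{L^2}\lesssim\|y_x(0)\|^2_{L^2}+E\min(1,E)+D.$$
Apply this to $u^{(\kappa)}$, whose energy is $E/\kappa$. Multiply by $\kappa^{2s-1}$ and sum over $\kappa$:
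$$\|u(t)\|^2_{\dot H^s}\lesssim_s\|u_0\|^2_{\dot H^s}+E^{2s-1}+\sum\kappa^{2s-1}D_\kappa.$$
Both $\varepsilon_\kappa^2$ and $c_\kappa^*$ are $O(\min(1,E/\kappa))$. So the first inequality in (8.2) bounds the last sum by $CE^{2s-1}$. Interpolation gives
$$E^{2s-1}\lesssim\|u_0\|^{4s-4}_{\dot H^{1/2}}\|u_0\|^2_{\dot H^s}.$$
This completes the proof of (1.3). ∎

## 9. Proof of Theorem 1.3

**Step 1. Decay.** In $\mathbb R^N$ we have $u_t=\partial_x(Ju_x)+O(|u_x|^2)$. So for fixed $\kappa$, the function $t\mapsto\|P_\kappa u(t)\|_{L^6}$ is Lipschitz. By (1.4) it lies in $L^6(\mathbb R)$, and hence it tends to zero.

Consequently $\|P_\kappa u\|_{L^\infty}+\|P_\kappa u_x\|_{L^3}\to0$ for each $\kappa$. By (1.3) and Bernstein's inequality, these norms are bounded by a summable sequence, uniformly in $t$. This proves (1.5).

Lemma 2.1(a) now gives $\sup_\lambda\|\rho_\lambda(t)\|_{L^\infty}\to0$. In particular, $\Sigma=\Sigma'=0$ for large $t$.

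**Step 2. The frequency distribution.** For large $t$, put $q=z_x$ and $q_1=Kq$. By (2.7), written in the chart, $\eta-q_1\to0$ in $H^1$. Using (3.5), (4.1) and (6.6), we see that the functions
$$m-|q_1|^2,\qquad j-iq_1\cdot\partial_xq_1,\qquad p-j,\qquad\Pi-2|\partial_xq_1|^2,\qquad f_1 \tag{9.1}$$
tend to zero in $L^1_x$, and that $\pi$ is bounded in $L^1_x$.

The functions $f_i,g_i$ were constructed independently of $I$. So $g_1,g_2\in L^1(\mathbb R^2)$ and $f_2\in L^{3/2}(\mathbb R^2)$. In particular, $\int m\,dx$ and $\int p\,dx$ converge as $t\to\infty$.

The same arguments apply to $u^{(\kappa)}$ for every real $\kappa>0$. (In Theorem 1.2 we reduce the smallness threshold by a fixed factor.) Let $\mathcal V$ be the real span of the functions
$$\frac1{\xi^2+\kappa^2},\qquad\frac\xi{\xi^2+\kappa^2},\qquad\kappa>0.$$
We conclude that $\int a|\hat q|^2d\xi$ converges for every $a\in\mathcal V$.

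Every real $a\in C_c(\mathbb R)$ is a limit of elements of $\mathcal V$ in the norm $\sup(1+|\xi|)|a(\xi)|$. Indeed, the complex span of $(\xi+i)\mathcal V$ contains $(\xi\pm i\kappa)^{-1}$ for all positive $\kappa\ne1$. These functions span a dense subspace of $C_0(\mathbb R)$, by uniqueness for the Stieltjes transform.

Since $q-u_x\to0$ in $L^2$, the $\dot H^{5/4}$ bound makes the measures $|\hat q|^2d\xi$ tight as $t\to\infty$. They therefore converge to a measure $\mu$ of mass $2E$. The $\dot H^{1/2}$ bound gives $\mu(\{0\})=0$.

**Step 3. Free transport.** Let $t_k\to\infty$. For $s>0$ and $\chi\in C_c^\infty+\mathbb R$, define
$$\mathcal W_k(s;\chi,a)=\int\chi(x/t_k)\,\big(a(-i\partial_x)q\big)\cdot q\,dx\ \Big|_{t=st_k}.$$
Test (5.1), and the $x$-derivative of (6.5), against $\chi(x/t_k)$ for $s_1t_k\le t\le s_2t_k$. The terms $g_1,g_2$ contribute $o(1)$. The term $\pi$ contributes $O(t_k^{-1})$, and by Hölder's inequality $f_2$ contributes $O(t_k^{-1/3})$. The commutators of $\chi(x/t_k)$ with $(\kappa\pm\partial_x)^{-1}$ have norm $O(t_k^{-1})$. By (9.1) at all scales, for $a\in\mathcal V$,
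$$\mathcal W_k(s_2;\chi,a)-\mathcal W_k(s_1;\chi,a)=\int_{s_1}^{s_2}\mathcal W_k(s;\chi',2\xi a)\,ds+o(1). \tag{9.2}$$

Suppose now that $\chi(0)=0$. Integrate (5.1) instead from a fixed time $t_0$. Let $k\to\infty$, and then let $t_0\to\infty$. This gives
$$\limsup_k\big|\mathcal W_k(s;\chi,(1+\xi^2)^{-1})\big|\lesssim Es\|\chi'\|_{L^\infty}. \tag{9.3}$$

A bounded sequence in $L^2$ has a subsequence with a Wigner measure [18]. Here this means that, for fixed $s$ and along a subsequence,
$$\mathcal W_k(s;\chi,a)\to\int\chi(x)a(\xi)\,d\mu_s\qquad(\chi\in C_c^\infty,\ a\in C_0),$$
where $\mu_s$ is a positive measure on $\mathbb R^2$. By (9.2) and a diagonal argument, one subsequence works for all $s>0$. Tightness in frequency extends the convergence to bounded continuous $a$.

By (9.2) and the density of $\mathcal V$,
$$\partial_s\mu_s+2\xi\,\partial_x\mu_s=0.$$
Apply (9.3) to $\chi=1-\chi_0(x/l)$, where $\chi_0$ is a cutoff equal to $1$ near $0$. Letting $l\to\infty$ shows that no mass is lost, so the $\xi$-marginal of $\mu_s$ is $\mu$. Letting $s\to0$ with $l$ fixed shows that $\mu_s\to\delta_0\otimes\mu$.

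Therefore $\mu_s$ is the image of $\mu$ under $\xi\mapsto(2s\xi,\xi)$. This limit does not depend on the sequence $t_k$. Taking $s=1$, we obtain (1.6) and
$$\big\|\big(\varphi(x/2t)-\varphi(-i\partial_x)\big)q(t)\big\|_{L^2}^2\to\int|\varphi(x/2)-\varphi(\xi)|^2d\mu_1=0$$
for $\varphi\in C_c^\infty$. Tightness in $x/t$ and in $\xi$ extends both statements to bounded continuous $\varphi$. ∎
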